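\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{\bf Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}{Corollary}[thmx]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Her}{\mathcal{H}}
\newcommand{\Wss}{W^{ss}_{\rm loc}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dbar}{\bar{\partial}}

\begin{document}
\title[Siegel disks of H\'enon maps]{Critical points on the boundaries of Siegel disks of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundaries of Siegel disks and Herman rings of dissipative complex H\'enon maps. We prove that they contain a critical point whenever the rotation number satisfies Herman's condition, in every degree and for every Jacobian of modulus less than one. The proof straightens the dynamics quasiconformally on non-holomorphic center manifolds, first along finite orbits and then along the whole boundary.
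\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $f$ be a H\'enon map of $\C^2$, that is, a finite composition of maps $(x,y)\mapsto(p(x)-by,x)$, where $p$ is a polynomial of degree at least two and $b\neq0$. The Jacobian of $f$ is a constant, which we also denote by $b$, and $f$ is {\it dissipative} if $|b|<1$. Let $\alpha$ be irrational. Suppose that $\varphi$ is an injective holomorphic immersion into $\C^2$ of the unit disk $\D$, or of an annulus $\{\rho<|\zeta|<1\}$ with $\rho>0$, such that
\begin{equation}\label{eq:rot}
f(\varphi(\zeta))=\varphi(e^{2\pi i\alpha}\zeta).
\end{equation}
If $\varphi$ is maximal with these properties, its image $\Sigma$ is a {\it Siegel disk}, respectively a {\it Herman ring}. These bounded curves are the attractors of the recurrent Fatou components other than basins of sinks \cite{BS}. By a {\it boundary} of $\Sigma$ we mean the cluster set of $\varphi$ along one boundary circle of its domain.

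In one variable, the expected obstruction to enlarging a Siegel disk is a critical point. Let $\Her$ be the set of irrational $\alpha$ such that every analytic circle diffeomorphism with rotation number $\alpha$ is analytically linearizable. It contains the Diophantine numbers, and was determined by Yoccoz \cite{Y}. For $\alpha\in\Her$, Ghys \cite{Gh} found a critical point on the boundary when the boundary is a Jordan curve, and Herman \cite{H} did so when the map is injective on the boundary. Some arithmetic condition is necessary. Later work removed the injectivity hypothesis for rotation numbers of bounded type (Graczyk and \'Swi\c{a}tek \cite{GS}) and for polynomials with two critical values (Ch\'eritat and Roesch \cite{CR}, following \cite{H} and \cite{R}). The statement for all polynomials and all $\alpha\in\Her$ appears as a conjecture in \cite{CR} and \cite{DLZ}.

In this paper we solve the corresponding problem for dissipative H\'enon maps. The appropriate notion of critical point for a surface diffeomorphism goes back to Pujals and Rodriguez Hertz \cite{PRH}; see also \cite{CP}, and \cite{V} for the complex case. We call a point $z$ {\it critical} if there is a nonzero tangent vector $\xi$ at $z$ with
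\begin{equation}\label{eq:crit}
\|df^k_z(\xi)\|\leq |b|^{k/2}\|\xi\|\quad\mbox{for all } k\in\Z.
\end{equation}
A point of homoclinic tangency satisfies \eqref{eq:crit} at a suitable place on its orbit. In general, critical points are the obstruction to a dominated splitting.

\begin{thmx}\label{thm:A}
Let $f$ be a dissipative H\'enon map with a Siegel disk or Herman ring $\Sigma$ of rotation number $\alpha\in\Her$. Then each boundary of $\Sigma$ contains a critical point.
\end{thmx}

Nothing is assumed about the topology of the boundary, the degree, or the size of $|b|<1$. Periodic disks and rings are covered by passing to an iterate. For a single factor, the theorem brings the boundary close to the critical points of $p$.

\begin{corx}\label{cor:strip}
If in addition $f(x,y)=(p(x)-by,x)$, then each boundary of $\Sigma$ meets the set $\{|p'(x)|\leq 2\sqrt{|b|}\}$.
\end{corx}

\begin{corx}\label{cor:smooth}
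Under the assumptions of Theorem \ref{thm:A}, no boundary of $\Sigma$ is a $C^1$-smooth Jordan curve.
\end{corx}

The closest earlier results in $\C^2$ are perturbative. For quadratic maps with golden mean rotation number and sufficiently small Jacobian, Gaidashev, Radu and Yampolsky \cite{GRY} proved by renormalization that the Siegel disk is bounded by a Jordan curve, and Yampolsky and Yang \cite{YY} proved that this curve is not $C^1$. In another direction, Lyubich and Peters \cite{LP} excluded rotation domains when $|b|<(\deg f)^{-2}$ and the entire Julia set has a dominated splitting.

Our starting point is the theorem of Lyubich, Radu and Tanase \cite{LRT} that, near a semi-neutral fixed point, the dynamics on a center manifold is quasiconformally conjugate to a holomorphic germ. They observed that the tangent planes of the center manifold become complex exponentially fast along orbits, so that the dilatations are summable. To use this idea along the boundary of $\Sigma$ we need a center manifold containing the boundary. By a theorem of Bonatti and Crovisier \cite{BC}, one exists provided that no strong stable manifold meets the set twice. This is the two-dimensional form of Herman's injectivity hypothesis. Most of our work goes into showing that it always holds, with no arithmetic condition.

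\begin{thmx}\label{thm:B}
Let $f$ be an injective holomorphic map from an open subset of $\C^2$ to $\C^2$. Let $\varphi$ be an injective holomorphic immersion of $\{\rho<|\zeta|<1\}$ satisfying \eqref{eq:rot}, where $\alpha$ is irrational with convergents $p_n/q_n$. Suppose that for some $\rho_0\in(\rho,1)$ the closure $\Lambda$ of $\varphi(\{\rho_0\leq|\zeta|<1\})$ is a compact subset of the domain of $f$, on which $f$ is partially hyperbolic. Then $f^{q_n}$ converges to the identity uniformly on $\Lambda$.
\end{thmx}

Partial hyperbolicity is defined in Section \ref{sec:structure}. Uniform recurrence of this kind was proved for hedgehogs by P\'erez-Marco \cite{PM2} and carried over to $\C^2$ in \cite{LRT}; in both cases an injective one-dimensional model is available from the outset. Theorem \ref{thm:B} also has a local consequence in one variable, which extends the theorem of \cite{GS} from bounded type to $\Her$.

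\begin{corx}\label{cor:1D}
Let $g$ be holomorphic on an open set $U\subset\C$, with a Siegel disk $\Delta\Subset U$ of rotation number $\alpha\in\Her$. Then $\partial\Delta$ contains a critical point of $g$.
\end{corx}

Section \ref{sec:1D} treats injective maps in dimension one. Section \ref{sec:structure} gives two versions of the straightening of \cite{LRT}. In Section \ref{sec:dist} we use the version for finite orbits to show that long iterates are almost linear at the scale of the gaps in the orbit. Section \ref{sec:rec} propagates this estimate from an invariant circle out to the boundary, and proves Theorem \ref{thm:B}. The other statements are proved in Section \ref{sec:cons}.

\section{Rotation domains in dimension one}\label{sec:1D}

Let $K\subset\C$ be a full continuum which is not a point, and let $h$ be univalent near $K$ with $h(K)=K$. Conjugating $h$ by the Riemann map of $\hat\C-K$ and reflecting gives an analytic circle diffeomorphism, called the {\it external map}.

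\begin{thm}[P\'erez-Marco \cite{PM1}]\label{thm:PM}
If $K$ contains a fixed point of $h$ with multiplier $e^{2\pi i\alpha}$, then the external map has rotation number $\alpha$.
\end{thm}

We need the theorem of Ghys and Herman for a map defined only near the closure of its rotation domain, on a surface which is not known to be planar.

\begin{prop}\label{prop:1D}
Let $S$ be a Riemann surface and let $\phi:\D\to S$ be univalent, with relatively compact image $D$. Let $h$ be univalent near $\overline D$, with $h(\phi(\zeta))=\phi(e^{2\pi i\alpha}\zeta)$ and $\alpha\in\Her$. Then $\phi$ extends univalently to a neighborhood of $\overline\D$.
\end{prop}

\begin{proof}
{\bf Step 1.} We extend $h$ to a closed surface. Embed a neighborhood of $\overline D$ in a closed Riemann surface. Since $\overline D$ is connected, its complement has finitely generated first homology, by duality. So only finitely many complementary components fail to be disks, and these have finite type. Replace each of them by one disk for each of its ends. We obtain a closed Riemann surface $\hat S$ containing a neighborhood of $\overline D$, in which all components of $\hat S-\overline D$ are disks. We call them {\it lakes}.

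The map $h$ permutes the ends of the lakes, and all but finitely many lakes lie in its domain. Redefining it on a closed disk inside each remaining lake gives an orientation-preserving diffeomorphism $H$ of $\hat S$, equal to $h$ near $\overline D$. On an infinite orbit of lakes, $H$ is non-conformal only finitely many times. Pushing forward the conformal structure of an early lake therefore gives an invariant structure of bounded dilatation on that orbit. By the Measurable Riemann Mapping Theorem, we may assume that $H$ is holomorphic outside a compact subset of $L_1\cup\dots\cup L_k$, where $L_1,\dots,L_k$ are lakes permuted by $H$. The structure on $D$ is unchanged.

\smallskip
\noindent{\bf Step 2.} The return map to $L_i$ induces, through the Riemann map of $L_i$, an analytic circle diffeomorphism. We claim that it has no periodic point.

No iterate of it is the identity, by analytic continuation to $D$. If it has a periodic point, then for some iterate $G$ of $H$ or $H^{-1}$ half of an attracting disk or petal gives a domain $V\subset L_i$ such that $G$ is holomorphic on $V$, $G(V)\subset V$, and the orbits in $V$ tend to $\partial L_i$. The images of a compact subset of $V$ have bounded hyperbolic diameter in $L_i$, so their diameters in $\hat S$ tend to zero. A path in $V$ with $c(t+1)=G(c(t))$ thus accumulates on a connected set of fixed points of $G$ in $\partial D$, which is a single point $p$. By the Snail Lemma \cite[Lemma 16.2]{M}, $p$ is attracting or parabolic. Then every point near $p$ converges to $p$ under $G$ or under $G^{-1}$. This is impossible for points of $D$.

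\smallskip
\noindent{\bf Step 3.} Let $g$ be the genus of $\hat S$. Choose $n\geq1$ so that $H^n$ fixes every $L_i$ and all its eigenvalues on $H_1(\hat S)$ have argument close to $0$. The product of their moduli is $1$ and their sum is an integer, so the sum is at least $2g$. By Step 2, the fixed points of $H^n$ in each $L_i$ have total index $1$. The other fixed points have positive index, because $H^n$ is holomorphic near them, and they include $\phi(0)$. The Lefschetz formula gives $2-2g\geq k+1$. Hence $\hat S$ is the sphere and $k\leq1$.

If $k=0$, then $H$ is a rotation of the sphere. If $k=1$, Theorem \ref{thm:PM} applies to $K=\hat S-L_1$. Since $\alpha\in\Her$, the external map is analytically linearizable. So $K$ lies in an invariant Jordan domain on which $H$ is holomorphic, and hence conjugate to a rotation. In both cases $D$ is a round disk compactly contained in a larger rotation domain of $H$. Thus $\overline D$ has arbitrarily small invariant Jordan neighborhoods. On such a neighborhood $H=h$ is holomorphic for the original structure, and its Riemann map, suitably scaled, extends $\phi$.
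\end{proof}

\section{Complex structures on center manifolds}\label{sec:structure}

\subsection{Preliminaries}
Let $f$ be injective and holomorphic near a compact set $\Lambda=f(\Lambda)\subset\C^2$. We say that $f$ is {\it partially hyperbolic} on $\Lambda$ if there is a continuous invariant splitting $E^c\oplus E^s$ into complex lines over $\Lambda$, and constants $C$ and $\theta<1$, such that
\[
\|df^k_z|_{E^s}\|\leq C\theta^k\min(1,\lambda_k(z)),\qquad\mbox{where }\lambda_k(z)=\|df^k_z|_{E^c}\|,\quad k\geq0 .
\]
Below, the constants $C$, $c>0$ and $\theta<1$ may change from line to line.

By averaging, choose continuous norms on $E^s$ and then on $E^c$ for which this holds with $C=1$. The {\it standard chart} at $z\in\Lambda$ is $(u,v)\mapsto z+ue^c+ve^s$, where $e^c\in E^c_z$ and $e^s\in E^s_z$ are unit vectors for these norms. In the charts at $z$ and $f(z)$,
\begin{equation}\label{eq:chart}
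f(u,v)=(a_zu,\,d_zv)+O(|u|^2+|v|^2),\qquad |d_z|\leq\theta\min(1,|a_z|).
\end{equation}
The {\it slope} of a vector $X$ is $v(X)/u(X)$.

By the stable manifold theorem \cite{HPS}, for small $h$ each $z\in\Lambda$ has a strong stable disk $W^{ss}_h(z)$. It is a graph over $\{|v|\leq h\}$, tangent to $E^s_z$ at $z$, and it depends continuously on $z$ in the $C^1$ topology. The map $f^k$ sends it into $W^{ss}_h(f^k(z))$ with Lipschitz constant $C\theta^k$. We fix one such size and write $\Wss(z)$ for the corresponding disk.

The next lemma says that the stable holonomy is nearly an isometry. It is a standard consequence of conformality along $E^c$, and we include the proof.

\begin{lemma}\label{lem:hol}
For every $\varepsilon>0$ there is $h>0$ with the following property. Let $z,z'\in\Lambda$, $x_1,x_2\in\Wss(z)$ and $x_1',x_2'\in\Wss(z')$, all six points being within $h$ of a point $z_*\in\Lambda$. If the chords $X=x_1'-x_1$ and $Y=x_2'-x_2$ have slopes of modulus at most $1$ in the chart at $z_*$, then $|u(Y)-u(X)|\leq\varepsilon|u(X)|$.
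\end{lemma}

\begin{proof}
By continuity of the splitting, we may use the charts along the orbit of $z$. Let $X_k,Y_k$ be the chords joining the $k$-th iterates. We follow them up to the first time $k_*\leq\infty$ at which $|X_k|\geq\sqrt h$. We have $X_{k+1}=M_kX_k$ and $Y_{k+1}=M_k'Y_k$, where the complex matrices $M_k,M_k'$ are averages of $df$ over the chords. They are within $C\sqrt h$ of the diagonal matrix in \eqref{eq:chart}, and within $Ch\theta^k$ of each other.

Hence the slopes stay bounded, and their difference $\delta_k$ satisfies $|\delta_{k+1}|\leq\theta|\delta_k|+Ch\theta^k$. At step $k$ the ratio $u(Y_k)/u(X_k)$ is multiplied by $1+O(\sqrt h\,|\delta_k|+h\theta^k)$. In total it changes by a factor $1+O(\sqrt h)$.

On the other hand, $Y_k-X_k$ is a difference of two chords of stable disks. So $|Y_k-X_k|/|X_k|$ is $O(\sqrt h)$ at $k=k_*$ if $k_*$ is finite, and tends to zero by domination if $k_*=\infty$. This also shows that $X$ and $Y$ can only vanish together. The lemma follows.
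\end{proof}

\subsection{Straightening along a compact set}

\begin{thm}[Bonatti--Crovisier \cite{BC}]\label{thm:BC}
Let $f$ be a diffeomorphism which is partially hyperbolic on $\Lambda$. If the strong stable manifold of each $z\in\Lambda$ meets $\Lambda$ only at $z$, then $\Lambda$ lies in the interior of a $C^1$ surface $W$, tangent to $E^c$ along $\Lambda$, such that $W\cap f(W)$ is a neighborhood of $\Lambda$ in $W$.
\end{thm}

The following proposition and its proof are those of \cite{LRT}, with $\Lambda$ in place of a fixed point. The passage from bounded dilatation to an invariant structure goes back to Sullivan \cite{Su}.

\begin{prop}\label{prop:QC}
There is a complex structure on a neighborhood $U$ of $\Lambda$ in $W$ for which $f:U\cap f^{-1}(U)\to U$ is holomorphic. Any open subset of $U$ invariant under $f^{-1}$ is a holomorphic curve in $\C^2$, and carries its usual structure.
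\end{prop}

\begin{proof}
Orient $W$ near $\Lambda$ by $E^c$, and let $\sigma_0$ be the conformal structure of the induced metric. For $x\in W$ put $\kappa(x)=|\det_\C(e_1,e_2)|$, where $e_1,e_2$ is a real orthonormal basis of $T_xW$. Then $e_2=\pm ie_1+O(\kappa(x))$, so the dilatation of $f|_W$ at $x$ is $1+O(\kappa(x))$. Moreover
\[
\kappa(f^k(x))=\kappa(x)\,\frac{|\det df^k_x|}{{\rm Jac}(df^k_x|_{T_xW})}.
\]
By domination, the fraction is less than $1/2$ on $\Lambda$ for some fixed $k$, and hence also near $\Lambda$. So if $U$ is small, then $\kappa(x)\leq C\theta^k$ whenever $x,f^{-1}(x),\dots,f^{-k}(x)\in U$. The dilatations along any orbit segment in $U$ therefore have a bounded product.

If $k$ is the largest such integer, give $x$ the structure $(f^k)_*\sigma_0$. If the whole backward orbit stays in $U$, then $\kappa(x)=0$, and we give $x$ the structure $\sigma_0$. The resulting structure is invariant and has bounded dilatation, so the Measurable Riemann Mapping Theorem applies. Finally, a $C^1$ surface on which $\kappa$ vanishes is a holomorphic curve.
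\end{proof}

\subsection{Straightening along a finite orbit}\label{sec:finite}
The same idea works along an orbit segment, with no hypothesis on strong stable manifolds. Let $z\in\Lambda$, $z_j=f^j(z)$ and $N\geq1$. Fix a small $\varrho>0$. Cutting off the nonlinear term of \eqref{eq:chart} at $z_j$ gives a diffeomorphism $f_j$ of $\C^2$. It equals $f$ on $\{|u|,|v|\leq\varrho\}$, and its derivative is everywhere within $C\varrho$ of the linear part.

Put $W_{-N}=\{v=0\}$ and $W_{j+1}=f_j(W_j)$ for $-N\leq j<0$. By domination, $W_j$ is the graph of a smooth function $\psi_j:\C\to\C$ with $\|d\psi_j\|\leq C\varrho\leq1$, $\psi_j(0)=0$ and $d\psi_j(0)=0$. In the coordinate $u$, the map $f_j:W_j\to W_{j+1}$ is a uniformly bi-Lipschitz diffeomorphism $g_j$ of $\C$ fixing $0$. Fix a disk $B=\{|u|<c\varrho\}$, with $c<1$, such that $g_j^{-1}(B)\subset\{|u|<\varrho/2\}$. On $B$, the map $g_j^{-1}$ represents $f^{-1}$.

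\begin{lemma}\label{lem:QCfinite}
There are $(1+C\varrho)$-quasiconformal homeomorphisms $\Psi_j$ of $\C$, $-N\leq j\leq0$, fixing $0$ and $1$, such that $\Psi_j\circ g_j^{-1}\circ\Psi_{j+1}^{-1}$ is holomorphic on $\Psi_{j+1}(B)$. The constant does not depend on $z$ or $N$.
\end{lemma}

\begin{proof}
At a point of $g_j^{-1}(B)$ the map $f_j$ is holomorphic, so the dilatation of $g_j$ is $1+O(|\dbar\psi_j|)$. The form $du\wedge dv$ restricts on $W_j$ to $\dbar\psi_j\,du\wedge d\bar u$. Hence at such a point
\begin{equation}\label{eq:dbar}
|\dbar\psi_{j+1}|\circ g_j=\frac{|\det df_j|}{{\rm Jac}\,g_j}\,|\dbar\psi_j|\leq\theta\,|\dbar\psi_j|.
\end{equation}
Let $\sigma_{-N}$ be the standard structure of $\C$. Let $\sigma_{j+1}$ be $(g_j)_*\sigma_j$ on $B$, and standard outside $B$. By \eqref{eq:dbar}, these structures have dilatation at most $\prod_{k\geq0}(1+C\varrho\theta^k)$. Take $\Psi_j$ to integrate $\sigma_j$.
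\end{proof}

\section{Distortion along an orbit}\label{sec:dist}

In this section $\Lambda$ is any partially hyperbolic set. We prove the following estimate, in which $\eta$ does not depend on the length of the orbit.

\begin{prop}\label{prop:dist}
For all $R,\varepsilon>0$ there is $\eta>0$ with the following property. Let $z\in\Lambda$, $z_j=f^j(z)$, $N\geq1$ and $r>0$. Suppose that
\begin{itemize}
\item[(i)] each of $z_{-N},\dots,z_0$ is within $\eta$ of another one of these points;
\item[(ii)] $\dist(z_i,\Wss(z_j))\geq r$ whenever $|i|,|j|\leq N$ and $0<|i-j|\leq N$.
\end{itemize}
Put $r_j=r/\lambda_{-j}(z_j)$ for $j\leq0$. Then for $-N\leq j\leq j+k\leq0$ and $|X|\leq Rr_j$,
\[
|f^k(z_j+X)-z_{j+k}-df^k_{z_j}(X)|\leq\varepsilon\, r_{j+k}.
\]
\end{prop}

We will puncture the surfaces $W_j$ along the stable disks of the orbit and apply the Schwarz Lemma. Removing an orbit in order to make inverse branches contract is a familiar device for rational maps; finite orbit segments are used in this way in \cite{LPS}. Our inverse branches are defined only on $B$, so each step has a loss. The point is that the sum of the losses is small.

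\subsection{Cusp coverings}
Let $P\subset\C$ be a finite set with at least two points, and let $p\in P$. Denote by $\pi=\pi_{P,p}:\D\to\C$ the holomorphic map with $\pi(0)=p$ whose restriction to $\D-\{0\}$ is the covering of $\C-P$ associated with a small loop around $p$. Put
\[
y(w)=-\log|w|,\qquad \mathcal E_{P,p}(u)=\sum_{\pi(w)=u}y(w)^2 .
\]

\begin{lemma}\label{lem:cusp}$\ $
\begin{itemize}
\item[a)] If $y(w)\geq\delta>0$, then $|\pi(w)-p|\leq C(\delta)\,\dist(p,P-\{p\})$.
\item[b)] If $p\in P'\subset P$ and $P'$ has at least two points, then $\mathcal E_{P,p}\leq\mathcal E_{P',p}$.
\item[c)] For $u\notin P$, the sum of $\min(1,y(w))^{3/2}$ over all $p\in P$ and all $w\in\pi_{P,p}^{-1}(u)$ is bounded by an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
a) Normalize so that $p=0$ and $1$ is a nearest other point of $P$. Maps $\D\to\C-\{1\}$ which vanish exactly at $0$ form a normal family on $\D-\{0\}$. By Rouch\'e's theorem they cannot converge to $\infty$. So they are uniformly bounded on compact subsets of $\D$.

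b) The inclusion $\C-P\subset\C-P'$ lifts to a holomorphic map $\iota:\D\to\D$ fixing $0$. Littlewood's inequality gives $\sum_{\iota(w)=w'}y(w)\leq y(w')$, and hence the same inequality for the squares.

c) Fix a lift $\tilde u$ of $u$ to the universal cover. The cusp neighborhoods $\pi_{P,p}(\{y>2\pi\})$ are bounded by horocycles of length $1$, so they lift to disjoint horoballs. These horoballs correspond bijectively to the terms of the sum, and a horoball at distance $t>0$ from $\tilde u$ corresponds to $y(w)=2\pi e^{-t}$. By comparing areas, at most $Ce^t$ of them lie within distance $t$ of $\tilde u$.
\end{proof}

\begin{lemma}\label{lem:loss}
Let $V\subset\C$ be a Jordan domain containing $p$, and let $(P_1,p_1)$ be another pair as above. Let $G:V\to\C$ be univalent, with $G(p)=p_1$ and $G^{-1}(P_1)\subset P$. Let $\mathcal D$ be the component of $\pi^{-1}(V)$ containing $0$. Then $G$ lifts to $\tilde G:(\mathcal D,0)\to(\D,0)$, with $\pi_{P_1,p_1}\circ\tilde G=G\circ\pi$, and
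\[
y\circ\tilde G\geq y-e
\]
for a nonnegative harmonic function $e$ on $\mathcal D$. For every continuous real function $\chi\in W^{1,2}$ which has compact support in $V$ and equals $1$ near $p$,
\[
2\pi e(0)\leq\int_\C\mathcal E_{P,p}\,|\nabla\chi|^2 .
\]
\end{lemma}

\begin{proof}
The inclusion $V-P\subset\C-P$ is injective on fundamental groups. So $\mathcal D-\{0\}$ is the covering of $V-P$ associated with a loop around $p$. Thus $\mathcal D$ is a disk and $G$ lifts. Write the Green function of $\mathcal D$ with pole at $0$ as $y-e$. The first inequality is the Schwarz Lemma.

Let $\tilde\chi$ be $\chi\circ\pi$ on $\mathcal D$ and zero elsewhere. The integral $I=\int y^2|\nabla\tilde\chi|^2$ is at most the integral in the statement, and we may assume that it is finite. We have
\[
|\nabla(\tilde\chi y)|^2=y^2|\nabla\tilde\chi|^2+\nabla y\cdot\nabla(\tilde\chi^2y).
\]
Integrating the last term along radii, we find that for large $t$ the Dirichlet integral of $\tilde\chi y$ over the annulus $\mathcal D\cap\{y<t\}$ equals $I+2\pi t$. This function has boundary values $0$ and $t$, and the annulus has modulus $(t-e(0)+o(1))/2\pi$. Therefore
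\[
I+2\pi t\geq\frac{2\pi t^2}{t-e(0)+o(1)} .
\]
Letting $t\to\infty$ gives $I\geq2\pi e(0)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dist}}
We use the objects of Section \ref{sec:finite}, with $\varrho$ small and fixed. In this proof $o(1)$ denotes a quantity which tends to zero with $\eta$, uniformly in $z$, $N$ and $r$.

\smallskip
\noindent{\bf Step 1.} We define the punctures. For $-N\leq j\leq0$, let $P_j$ be the set of $u$ with $|u|\leq\varrho$ such that the point $(u,\psi_j(u))$ of $W_j$ lies on $W^{ss}_\varrho(z_i)$ for some $i$ with $-N\leq i\leq N+j$. Each stable disk contributes at most one point, and $0\in P_j$. By the invariance of stable disks,
\[
g_{j-1}(P_{j-1})\cap B\subset P_j .
\]

Two punctures with indices $i,i'$ such that $0<|i-i'|\leq N$ are at distance at least $cr$. Indeed, Lemma \ref{lem:hol} compares their chord with the chord of slope $0$ from $z_i$ to $\Wss(z_{i'})$, to which (ii) applies. By (i), $P_j$ contains a nonzero point of modulus $o(1)$.

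Let $\pi_j$ be the cusp covering of the pair $(\Psi_j(P_j),0)$. By Lemma \ref{lem:cusp} a) and the equicontinuity of normalized quasiconformal maps, for every fixed $\delta>0$,
\begin{equation}\label{eq:tiny}
|\Psi_j^{-1}\circ\pi_j|=o(1)\quad\mbox{on }\{y\geq\delta\}.
\end{equation}
For $-N<j\leq0$, Lemma \ref{lem:loss} applies to $\Psi_{j-1}\circ g_{j-1}^{-1}\circ\Psi_j^{-1}$ on $\Psi_j(B)$. It gives a domain $\mathcal D_j$, a lift $\tilde G_j$, and a harmonic function $e_j$.

\smallskip
\noindent{\bf Step 2.} We show that
\begin{equation}\label{eq:sum}
\sum_{-N<j\leq0}e_j(0)=o(1).
\end{equation}
Fix $\varrho'\ll\varrho$, and cover $\Lambda$ by finitely many balls of radius $\varrho'$ centered on $\Lambda$. It suffices to sum over those $j$ for which $z_j$ lies in one of these balls, with center $z_*$.

Consider the points $z_i$, $-N\leq i\leq0$, lying within $2\varrho'$ of $z_*$. Their disks $W^{ss}_\varrho(z_i)$ cut the axis $\{v=0\}$ of the chart at $z_*$ in a set $Q\subset\{|u|\leq C\varrho'\}$, and distinct indices give distinct points, as in Step 1. The set $Q$ does not depend on $j$. Let $p_j\in Q$ be the point given by $z_j$. By (i), $\dist(p_j,Q-\{p_j\})=o(1)$.

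The same disks cut $W_j$. This defines a map $Q\to P_j$ sending $p_j$ to $0$. By Lemma \ref{lem:hol}, it differs from an orientation-preserving isometry by a map with small Lipschitz constant. Kirszbraun's theorem extends it to a homeomorphism $\Phi_j$ of $\C$ of the same form. If $\varrho$ is small enough, then $\Psi_j\circ\Phi_j$ is $5/4$-quasiconformal.

Fix a smooth function $\chi$ supported in $\frac12B$ and equal to $1$ on $\frac14B$. Then $\chi\circ(\Psi_j\circ\Phi_j)^{-1}$ is allowed in Lemma \ref{lem:loss}. By Lemma \ref{lem:cusp} b), in the resulting bound for $e_j(0)$ we may keep only the punctures $\Psi_j(\Phi_j(Q))$. The map $\Psi_j\circ\Phi_j$ lifts, through the two cusp coverings, to a $5/4$-quasiconformal homeomorphism of $\D$ fixing $0$. By Mori's theorem \cite{Ahl}, the lift sends a point at a small level $y$ to a level at most $Cy^{4/5}$. Over the support of $\nabla\chi$ all levels for $\pi_{Q,p_j}$ are $o(1)$, by Lemma \ref{lem:cusp} a). Since Dirichlet integrands are quasi-invariant, we obtain
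\[
e_j(0)\leq C\int_\C\ \sum_{\pi_{Q,p_j}(w)=u}y(w)^{8/5}\,|\nabla\chi(u)|^2
\leq o(1)\int_\C\ \sum_{\pi_{Q,p_j}(w)=u}y(w)^{3/2}\,|\nabla\chi(u)|^2 .
\]
The points $p_j$ are distinct, so Lemma \ref{lem:cusp} c) gives \eqref{eq:sum}.

\smallskip
\noindent{\bf Step 3.} We pull back a large disk. Fix $R_1\gg R$. Separating the indices $i\geq0$ from $i\leq0$, we see that $P_0$ is a union of two $cr$-separated sets, both containing $0$. So there is a circle centered at $0$, of radius between $R_1r$ and $2R_1r$, which together with one of its radii stays at distance at least $c(R_1)r$ from $P_0-\{0\}$.

Join a point $u$ of this circle to $0$ by an arc of at most half the circle followed by that radius. A thin neighborhood of this path is a simply connected domain avoiding $P_0-\{0\}$, in which the hyperbolic distance from $0$ to $u$ is at most $C(R_1)$. Such a bound survives the application of $\Psi_0$. The image domain lifts through $\pi_0$, with $0$ going to $0$. By the Schwarz Lemma, $\Psi_0(u)=\pi_0(w)$ for some $w$ with $y(w)\geq2\delta$, where $\delta=\delta(R_1)>0$.

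By \eqref{eq:tiny}, each $\mathcal D_j$ contains $\{y\geq\delta/2\}$ when $\eta$ is small. Harnack's inequality gives $e_j\leq C(\delta)e_j(0)$ on $\{y\geq\delta\}$. By \eqref{eq:sum}, we can therefore apply $\tilde G_0,\tilde G_{-1},\dots,\tilde G_{-N+1}$ to $w$ in turn without leaving $\{y\geq\delta\}$. By \eqref{eq:tiny} again, all pullbacks of the circle lie within $o(1)$ of $0$. The $g_j$ are homeomorphisms of $\C$, so the same holds for the disks
\[
D_0=\{|u|<R_1r\},\qquad D_j=g_j^{-1}(D_{j+1}),\quad -N\leq j<0 .
\]
In particular they lie in $B$. Since $\psi_{-N}=0$, it follows from \eqref{eq:dbar} that $\psi_j$ and $g_j$ are holomorphic on $D_j$.

\smallskip
\noindent{\bf Step 4.} We pass from disks to balls. Changing $R$ and $\varepsilon$ by bounded factors, we may define $r_j$ using the norms of the standard charts. Let $H_j=g_{-1}\circ\dots\circ g_j:D_j\to D_0$, so that $|H_j'(0)|=r/r_j$. By Koebe's theorem, $r_j=o(1)$, and on $\{|u|\leq4Rr_j\}$ we have $H_j'/H_j'(0)=1+O(R/R_1)$. By the Schwarz Lemma, $|\psi_j'|=O(R/R_1)$ there.

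Write the orbit of a point as $(u_j,\psi_j(u_j)+t_j)$. As long as $|u_j|,|t_j|\leq3Rr_j$, formula \eqref{eq:chart} gives
\[
t_{j+1}=(d_{z_j}+o(1))\,t_j,\qquad u_{j+1}=g_j(u_j)+o(1)\,t_j .
\]
So $|t_j|/r_j$ decays geometrically, and the increments $|H_{j+1}(u_{j+1})-H_j(u_j)|$ have sum $o(r)$. By induction, an orbit which starts in the bidisk of radius $Rr_j$ obeys these bounds until time $0$. Both of its coordinates differ from those of the linearized orbit by $(O(R^2/R_1)+o(1))\,r_{j+k}$ at time $j+k$. We choose first $R_1$ and then $\eta$. \qed

\section{Recurrence up to the boundary}\label{sec:rec}

In this section we prove Theorem \ref{thm:B}. For $\rho_0\leq s<1$ let
\[
A_s=\varphi(\{\rho_0\leq|\zeta|\leq s\}).
\]
Tangent vectors to $A_s$ have bounded backward orbits which do not tend to zero. By domination, they lie in $E^c$. Fix $\sigma>0$ so that the sine of the angle between $E^c$ and $E^s$ is at least $2\sigma$ on $\Lambda$. For a given $n$, write
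\[
q=q_n,\quad q'=q_{n+1},\quad T=f^q,\quad F=f^{q'},\quad m(z)=|Tz-z|,
\]
and let $\gamma=(q_{n+1}\alpha-p_{n+1})/(q_n\alpha-p_n)\in(-1,0)$.

Let $\eta>0$. We call $s$ {\it admissible} if the following hold for all $z\in A_s$:
\begin{itemize}
\item[a)] $m(z)\leq\eta$;
\item[b)] $m(Fz)/m(z)$ lies in $[1/2,2]$, and so does $m(f^kz)/(\lambda_k(z)m(z))$ for $0\leq k\leq q'$;
\item[c)] $\dist(z,\Wss(f^jz))\geq\sigma m(z)$ for $0<|j|<q'$;
\item[d)] $|T^2z-z-2(Tz-z)|$ and $|Fz-z-\gamma(Tz-z)|$ are at most $m(z)/100$.
\end{itemize}
We will show that these inequalities improve themselves.

\begin{lemma}\label{lem:base}
Uniformly on the circle $A_{\rho_0}$, as $n\to\infty$, the two quantities in {\rm d)} are $o(m(z))$, and $|f^jz-z|\geq(1-o(1))m(z)$ for $0<|j|<q'$. For any $\eta$, the number $\rho_0$ is admissible when $n$ is large.
\end{lemma}

\begin{proof}
The map $\varphi$ embeds the circle smoothly, and $\dist(j\alpha,\Z)\geq\dist(q\alpha,\Z)$ for $0<|j|<q'$. This gives the first sentence, together with a) and d). For $z=\varphi(\zeta)$, the number $m(z)$ is asymptotically proportional to $|\varphi'(\zeta)|$, and $\lambda_k(z)=|\varphi'(e^{2\pi ik\alpha}\zeta)|/|\varphi'(\zeta)|$. This gives b).

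Distinct points of the circle are not forward asymptotic. By compactness, if $\Wss(f^jz)$ passes within $m(z)$ of $z$, then $|f^jz-z|=o(1)$. The chord $f^jz-z$ is then almost tangent to $E^c$, so the distance in c) is at least $(2\sigma-o(1))m(z)$.
\end{proof}

In the next three lemmas $s$ is admissible. The symbol $o(1)$ now refers to the limit $\eta\to0$, $n\to\infty$. It is uniform in $s$, in the points of $A_s$, and in the number of iterates.

\begin{lemma}\label{lem:lin}
Fix $R$. For $z\in A_s$, $0\leq k\leq2q'$ and $|X|\leq Rm(z)$,
\[
f^k(z+X)=f^kz+df^k_z(X)+o(m(f^kz)).
\]
\end{lemma}

\begin{proof}
Let $z_j=f^jz$, and choose $i\in[0,q')$ with $m(z_i)$ minimal. By b), $m(z_j)\geq cm(z_i)$ for $|j|\leq4q'$, and $m(z_{i+lq'})\leq4m(z_i)$ for $l=0,1,2$. We apply Proposition \ref{prop:dist} at each of the three points $z_{i+lq'}$, with $N=q'-1$ and $r=c\sigma m(z_i)$.

Hypothesis (ii) follows from c). Any block of $q'$ consecutive orbit points containing $x$ also contains $Tx$ or $F^{-1}Tx$. By a) and d), these are within $3\eta$ of $x$, which gives (i). By b), the radii $r_j$ of the proposition are comparable to the values of $m$ along the orbit.

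The passage from time $0$ to time $k$ consists of at most three pieces covered by the proposition and two single steps. On each piece the derivative is bounded when lengths are measured in units of $m$. The estimates can therefore be composed.
\end{proof}

Apply the lemma at $T^{-1}z$, with $k=q$ and $X=z-T^{-1}z$. By domination and b), the vector $Tz-z$ lies in $E^c_z$ up to an error $o(m(z))$. We define the {\it rescaled chart} at $z\in A_s$ by
\[
(u,v)\mapsto z+u\,(Tz-z)+v\,m(z)\,e^s .
\]
By b) and d), $\lambda_q(z)$ is comparable to $1$. So on any fixed bidisk of this chart,
\begin{equation}\label{eq:T}
T(u,v)=(1+\tau u,\,0)+o(1),\qquad |\tau-1|\leq\tfrac1{100}+o(1),
\end{equation}
where $\tau=\tau(z)$, and the bound on $\tau$ comes from d). If $x\in A_s$ lies in the bidisk, then $Tx-x$ is also almost parallel to $E^c$. It follows that
\begin{equation}\label{eq:flat}
v(x)=o(1),\qquad m(x)/m(z)=|1+(\tau-1)u(x)|+o(1).
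\end{equation}

Let $c_j(z)$ be the $u$-coordinate of $f^jz$ in the rescaled chart at $z$. Local estimates alone would allow $c_j$ to drift along a long path in $A_s$. We exclude this by applying Cauchy's theorem on an auxiliary holomorphic curve.

\begin{lemma}\label{lem:cons}
Let $0<j\leq2q'$. Suppose that $|f^jz-z|\leq3m(z)$ for all $z$ on a path in $A_s$. Then $c_j$ is constant up to $o(1)$ along the path, whatever its length.
\end{lemma}

\begin{proof}
Consider the analytic set
\[
\mathcal C=\{x:\ \det\big(Tx-x,\ dT_x(Tx-x)\big)=0\}.
\]
Let $z\in A_s$, and work in the bidisk $\{|u|,|v|\leq5\}$ of the rescaled chart at $z$. By \eqref{eq:T} and Cauchy's estimates, the determinant is $\tau(1+(\tau-1)u)\,v+o(1)$. So $\mathcal C$ meets the bidisk in a single holomorphic graph $v=o(1)$. Let $\hat z$ be the point of this graph with $u=0$.

On the bidisk, $dT_x$ has one eigenvalue near $1$ and one near $0$. Let $\omega_x$ be the left eigenvector for the first, normalized by $\omega_x(Tx-x)=1$. This defines a holomorphic $1$-form, independent of the chart, with
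\[
\omega=\frac{du}{1+(\tau-1)u}+o(1).
\]
Put $\Theta(x)=\omega_x(f^jx-x)$.

Now let $z$ be on the path. By \eqref{eq:flat} and b), $\lambda_j(z)$ is bounded. Lemma \ref{lem:lin} then gives $u\circ f^j=c_j(z)+\tau_ju+o(1)$ for some bounded $\tau_j$. The identity $Tf^jz=f^jTz$ yields $1+\tau c_j=c_j+\tau_j+o(1)$. Hence, on any fixed bidisk,
\begin{equation}\label{eq:fj}
u\circ f^j-u=c_j(z)\,(1+(\tau-1)u)+o(1).
\end{equation}
Thus $\Theta=c_j(z)+o(1)$ on the bidisk of radius $5$ at $z$.

By \eqref{eq:flat}, $f^jz-z=c_j(z)(Tz-z)+o(m(z))$. Lemma \ref{lem:lin} transports this relation to each point $z_k=f^kz$ with $0\leq k<q'$. So $c_j(z_k)=c_j(z)+o(1)$, and $\Theta=c_j(z)+o(1)$ on the bidisks at all these points.

Since $q$ and $q'$ are coprime, the rule $k\mapsto k^+=k+q \bmod q'$ orders these $q'$ points in a single cycle. The point $z_{k^+}$ is $Tz_k$ or $F^{-1}Tz_k$. By b) and d) it lies in a fixed bidisk of the chart at $z_k$. By d) and \eqref{eq:fj} for the iterate $F$, its $u$-coordinate is within $1/10$ of the interval $[1,2]$. Join $\hat z_k$ to $\hat z_{k^+}$ by the arc of $\mathcal C$ lying over a straight segment in this coordinate. On this arc,
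\[
{\rm Re}\int\omega\geq\tfrac12,\qquad\int|\omega|\leq3 .
\]
The arcs form a loop $\ell(z)$, and these two inequalities imply that
\[
\oint_{\ell(z)}\Theta\,\omega\ \Big/\oint_{\ell(z)}\omega=c_j(z)+o(1).
\]
As $z$ moves along the path, $\ell(z)$ moves continuously in the smooth part of the complex curve $\mathcal C$, where $\omega$ and $\Theta\,\omega$ are closed forms. So the left side is constant.
\end{proof}

\begin{lemma}\label{lem:strict}
If $\eta$ is small and $n$ is large, then the inequalities in {\rm b)}, {\rm c)} and {\rm d)} are strict on $A_s$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:lin} with $X=Tz-z$ gives $m(f^kz)=(1+o(1))\lambda_k(z)m(z)$. By \eqref{eq:flat}, $m(Fz)/m(z)$ is within $1/10$ of $1$. This proves the claim for b).

Join $z$ to $A_{\rho_0}$ by a path in $A_s$. Lemmas \ref{lem:base} and \ref{lem:cons} give $c_{2q}(z)=2+o(1)$ and $c_{q'}(z)=\gamma+o(1)$. Together with \eqref{eq:flat}, this proves the claim for d).

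For c), let $z'=f^jz$ with $0<|j|<q'$, and suppose that some $x\in\Wss(z')$ has $|x-z|\leq\sigma m(z)$. Put $M=\max(m(z),m(z'))$. Then
\[
|x-z'|\leq|x-Tx|+|Tx-Tz'|+|Tz'-z'|\leq CM+C\theta^q|x-z'| .
\]
So $|x-z'|$ and $|z-z'|$ are $O(M)$. Apply \eqref{eq:flat} in the chart at whichever of $z,z'$ has $m=M$. It shows that $z'-z$ lies in $E^c$ up to $o(M)$, while $x-z'$ lies in $E^s$ up to $o(M)$. By the choice of $\sigma$, we get $|z'-z|\leq(1/2+o(1))M$. By \eqref{eq:flat} again, both $m(z)$ and $m(z')$ exceed $0.9M$.

Thus $|f^{|j|}w-w|\leq0.6\,m(w)$, where $w$ is the earlier of the orbit points $z,z'$. Move $w$ along a path in $A_s$ to $A_{\rho_0}$. By Lemma \ref{lem:cons} and \eqref{eq:flat}, the ratio $|f^{|j|}w-w|/m(w)$ is at most $0.7$ for as long as it has stayed below $3$. So it is at most $0.7$ at the end of the path, which contradicts Lemma \ref{lem:base}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:B}.}
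Fix any sufficiently small $\eta$. We claim that for large $n$ the inequality a) is also strict on $A_s$, for every admissible $s$. Otherwise there are infinitely many $n$ for which some point $z^{(n)}$ of an admissible $A_s$ has $m(z^{(n)})=\eta$. By \eqref{eq:T}, $|f^{q_n}x-x|\geq c\eta$ for all $x$ in the ball of radius $c\eta$ about $z^{(n)}$. The centers accumulate in $\Lambda$, so infinitely many of these balls contain one and the same point $x=\varphi(\zeta)$. But $f^{q_n}x\to x$, a contradiction.

Now fix a large $n$. The admissible values of $s$ form a closed subinterval of $[\rho_0,1)$, which contains $\rho_0$ by Lemma \ref{lem:base}. Conditions a)--d) are finitely many inequalities between continuous functions of $z$, and they are strict for admissible $s$. So the interval is also open, and every $s$ is admissible. By a) and continuity, $|f^{q_n}z-z|\leq\eta$ on $\Lambda$. \qed

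\section{Dynamical consequences of Theorem \ref{thm:B}}\label{sec:cons}

We use the following form of the Sacker--Sell criterion; see \cite{DFLY}.

\begin{thm}\label{thm:SS}
Consider a continuous $SL(2,\C)$-cocycle over a homeomorphism of a compact metric space. Suppose that there is no unit vector all of whose forward and backward images have norm at most $1$. Then there is a continuous invariant splitting into an exponentially contracted line and an exponentially expanded line.
\end{thm}

Apply this to $df/\sqrt b$. It shows that a dissipative H\'enon map is partially hyperbolic on every compact invariant set without critical points.

\begin{lemma}\label{lem:noncrit}
Let $f$ be a dissipative H\'enon map. If a vector $\xi_0\neq0$ at $z$ satisfies $\log\|df^k_z(\xi_0)\|=o(|k|)$ as $k\to\pm\infty$, then $z$ is not critical.
\end{lemma}

\begin{proof}
Nonzero multiples of $\xi_0$ violate \eqref{eq:crit} as $k\to+\infty$. If $\xi$ is independent of $\xi_0$, then $\|df^k_z(\xi)\|\,\|df^k_z(\xi_0)\|\geq c|b|^k$, so $\xi$ violates \eqref{eq:crit} as $k\to-\infty$.
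\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:A}.}
Since $\Her=-\Her$, it is enough to treat the boundary $\Gamma$ corresponding to $|\zeta|=1$. Suppose that it contains no critical point. Choose radii $\rho_0<\rho_1<\rho_2<1$ in the domain of $\varphi$, and let
\[
\Lambda=\varphi(\{\rho_0\leq|\zeta|<1\})\cup\Gamma .
\]
By Lemma \ref{lem:noncrit}, no point of $\Sigma$ is critical, so $f$ is partially hyperbolic on $\Lambda$. By Theorem \ref{thm:B}, no two distinct points of $\Lambda$ are forward asymptotic. Theorem \ref{thm:BC} and Proposition \ref{prop:QC} give a Riemann surface $U\supset\Lambda$ on which $f$ is holomorphic near $\Lambda$. By invariance of domain, $\varphi$ maps $\{\rho_0<|\zeta|<1\}$ onto an open subset of $U$, and by Proposition \ref{prop:QC} it does so conformally.

Remove the circle $\varphi(\{|\zeta|=\rho_1\})$ from $U$, and glue in the disk $\{|\zeta|<\rho_2\}$ by means of $\varphi$ along $\{\rho_1<|\zeta|<\rho_2\}$. We obtain a Riemann surface $S$ and a univalent map $\phi:\D\to S$ with relatively compact image, equal to $\varphi$ for $|\zeta|>\rho_1$. The map $f$, completed by the rotation on the new disk, is univalent near the closure of $\phi(\D)$.

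By Proposition \ref{prop:1D}, $\phi$ extends univalently to $\{|\zeta|<1+\varepsilon\}$ for some $\varepsilon>0$. For small $\varepsilon$, the image of $\{\rho_1<|\zeta|<1+\varepsilon\}$ is an invariant open subset of $U$. By Proposition \ref{prop:QC} it is a holomorphic curve in $\C^2$. So $\varphi$ extends across the unit circle as a holomorphic immersion satisfying \eqref{eq:rot}.

The extension is injective. Indeed, a single coincidence $\varphi(c\zeta)=\varphi(\zeta)$ spreads by \eqref{eq:rot} to a circle, and so holds identically. If $|c|=1$, then $c=1$ by the injectivity of the original map. If $|c|\neq1$, the maximum principle makes $\varphi$ constant. We have contradicted the maximality of $\Sigma$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:strip}.}
Take a critical point of the boundary $\Gamma$, with orbit $(x_k,y_k)$, and a vector $\xi$ as in \eqref{eq:crit}. Let $\beta^2=b$, and write the first coordinate of $df^k(\xi)$ as $\beta^kw_k$. The sequence $(w_k)_{k\in\Z}$ is bounded and nonzero, and
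\[
p'(x_k)\,w_k=\beta\,(w_{k+1}+w_{k-1}).
\]
Taking $k$ with $|w_k|$ close to the supremum gives $\inf_k|p'(x_k)|\leq2|\beta|$. Since $\Gamma$ is compact and invariant, the corollary follows. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:smooth}.}
Suppose that a boundary $\Gamma$ is a $C^1$-smooth Jordan curve. The radial limits of the bounded map $\varphi$ carry Lebesgue measure to an ergodic invariant measure on $\Gamma$. It has no atoms, since $\varphi$ is not constant. So the circle diffeomorphism $f|_\Gamma$ has no periodic point, and it is uniquely ergodic. Consequently $\frac1k\log\|df^k|_{T\Gamma}\|$ converges uniformly to a constant. The constant is zero, because $f^k(\Gamma)=\Gamma$ has fixed length. By Lemma \ref{lem:noncrit}, $\Gamma$ contains no critical point, contrary to Theorem \ref{thm:A}. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:1D}.}
Suppose that $g'\neq0$ on $\overline\Delta$. Then there is $\delta>0$ such that distinct points of $\overline\Delta$ with the same image are at least $\delta$ apart. Let $\phi:\D\to\Delta$ be the linearizing map. For $0<\varepsilon<1/2$ put
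\[
f(x,y)=(g(x),\,x+\varepsilon y),\qquad
\varphi(\zeta)=\Big(\phi(\zeta),\ \sum_{k\geq0}\varepsilon^k\phi(e^{-2\pi i(k+1)\alpha}\zeta)\Big).
\]
Then \eqref{eq:rot} holds, and $|y|\leq M:=2\sup|\phi|$ on the closure of $\varphi(\D)$. If $2\varepsilon M<\delta$, then $f$ is injective on this closure, and hence near it. If also $\varepsilon<\min_{\overline\Delta}|g'|$, then $f$ is partially hyperbolic there, with $E^s$ vertical.

By Theorem \ref{thm:B}, $g^{q_n}$ converges to the identity on $\overline\Delta$. So $g$ is injective on $\overline\Delta$, and therefore univalent near it. Proposition \ref{prop:1D} now contradicts the maximality of $\Delta$. \qed

\end{document}
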